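\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\emph{#1}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\length}{length}

\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{definition}[example]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[example]{Lemma}
\newtheorem{proposition}[example]{Proposition}
\newtheorem{theorem}[example]{Theorem}
\newtheorem{corollary}[example]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[example]{Remark}
\newtheorem{convention}[example]{Convention}
\numberwithin{equation}{section}

\begin{document}
\title[Witt vectors]{Witt vectors and singular points of plane algebraic curves}
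\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the singularities of an algebraic curve in $\CC^2$ by regarding its Puiseux roots as Witt vectors in large characteristic. On an irreducible curve of degree $d$ and geometric genus $g$, a point of multiplicity $m$ has Milnor number, and hence all signatures, of size $O(m(d+g)\log^2d)$, whatever the other singular points are. Borodzik's signature inequality gives in general a bound of order $d^2$. For an $A_{2k}$ singularity on a polynomial curve of bidegree $(p,q)$ we get $k=O(q\log p+p\log^2p)$ in place of about $pq/4$. Both estimates are optimal up to the logarithmic factors.
\end{abstract}
\maketitle

\section{Introduction}
Let $C\subset\CC^2$ be an irreducible algebraic curve of degree $d$ and geometric genus $g$. Let $L_k$ be the links of its singular points and $L_\infty$ its link at infinity. For a link $L$ with $c(L)$ components, signature $\sigma(L)$ and nullity $\nul(L)$ (equal to $1$ for knots), put $w(L)=-\sigma(L)+\nul(L)-c(L)$. The main theorem of Borodzik \cite[Theorem 5.13]{Bo} bounds the singularities of $C$ by
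\begin{equation}\label{eq:bo}
\sum_k w(L_k)\le w(L_\infty)+2\bigl(g+c(L_\infty)-1\bigr).
\end{equation}
There is a version for Tristram--Levine signatures $\sigma_\zeta$ \cite[Theorem 6.7]{Bo}, which Borodzik and N\'emethi \cite{BN} turned into a semicontinuity of spectra. Ordinary double points do not enter \eqref{eq:bo}, so the inequality applies to curves with any number of them. For instance, if $C$ is parametrized by polynomials of degrees $p$ and $q$ and has a branch of type $A_{2k}$, then $k$ is at most about $pq/4$ \cite[Corollary 5.19]{Bo}. Borodzik and \.Zo\l\k{a}dek \cite{BZ} had obtained this estimate from the BMY inequality. That inequality gives linear bounds for rational cuspidal curves \cite{Or}, but they deteriorate as nodes are added. For comparable $p$ and $q$, all published bounds on $k$ known to us are quadratic.

Our aim is to show that the true order of growth is almost linear. We attach to a singular point $z$ numbers $e_n(z)$, $n\ge1$, which measure the contact between its Puiseux roots beyond order $n-1$. For $n\ge2$ they vanish at nodes, as $w$ does. Theorem~\ref{main} bounds their sum by the bidegree of the curve and the Euler characteristic of its normalization.

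If $C$ is transverse to the line at infinity, the right hand side of \eqref{eq:bo} is $d^2/2+2g+O(d)$. In Corollary~\ref{corsig} we show that every singular point, of multiplicity $m_k$ and Milnor number $\mu_k$, satisfies
\begin{equation}\label{eq:intro}
|\sigma_\zeta(L_k)|\le\mu_k\le 12\,(m_k-1)(d+g)\Bigl(1+\Bigl\lceil\log_2\frac{d^2}{d+g}\Bigr\rceil\Bigr)^2 ,
\end{equation}
and we give a version for any set of singular points. We also show that the sum in \eqref{eq:bo}, taken over all points of multiplicity two, is at most $38d\sqrt{d+g}$. For bounded multiplicity these bounds are $o(d^2)$ in the whole range $g=o(d^2)$. For polynomial curves, Corollary~\ref{corpol} replaces $pq/4$ by
\[
k\le\tfrac32(n+1)(q+2np),\qquad n=\lceil\log_2p\rceil .
\]
Up to the logarithms, this bound and \eqref{eq:intro} are optimal (Example~\ref{exsharp}). We do not know whether the logarithms can be removed. The gain is in the order of growth: \eqref{eq:bo} remains the better tool in small degrees, for $g$ comparable to $d^2$, and for counting ordinary multiple points.

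The idea is to reduce the curve modulo $\ell^n$, where $\ell$ is a large prime. Its Puiseux roots then become points of the $n$-dimensional group of Witt vectors, and their orders of contact drop by at most $n-1$. We prove that such points always behave like points in general position. An interpolation determinant is therefore non-zero, and we compare its zeros with its poles.

Several ingredients are borrowed. Using Witt components as extra coordinates is the idea of Buium's $p$-jets \cite{Bu}. Lemma~\ref{product} is modelled on Faltings' product theorem \cite{Fa}. Proposition~\ref{dyson} is an analogue of Dyson's lemma in the form of Esnault and Viehweg \cite{EV}, and we deduce it from the product theorem in the manner of Nakamaye \cite{Na}. Those results concern products in characteristic zero. The new point is that on the Witt group the Cartier operator excludes the inseparable subvarieties which would otherwise spoil them. The determinant is used as in the method of Bombieri and Pila \cite{BP}. For unions of curves of bounded degree, the exponent $1+1/n$ of Theorem~\ref{main} occurs in the counts of tangency points in \cite{ESZ,Za}.

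\begin{convention}
From now on $C=\{F=0\}$, where $F\in\CC[x,y]$ is reduced, possibly reducible, and monic in $y$. The last condition can always be achieved by a linear change of coordinates. We put $p=\deg_yF$, $q=\deg_xF$ and assume $p\ge2$. We fix an integer $n\ge1$ and write $f(t)=t^{1+1/n}-t$.
\end{convention}

\section{Clusters related to singular points}
Let $\hat C$ be the normalization of $C$. The map $x\colon\hat C\to\CC$ is finite of degree $p$. Its total ramification is
\[R=p-\chi(\hat C).\]
If $C$ is irreducible, then $R=p+2g+c(L_\infty)-2$.

Over a point $x_0\in\CC$ the polynomial $F$ has $p$ Puiseux roots $y_1,\dots,y_p$. We normalize orders by $\ord(x-x_0)=1$. A root is \emph{ramified} if it is not a power series in $x-x_0$. A point of $\hat C$ with ramification index $j\ge2$ accounts for $j\le2(j-1)$ roots. Hence there are at most $2R$ ramified roots over all $x_0$ together.

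\begin{definition}
Let $z=(x_0,y_0)\in C$ and consider the roots over $x_0$ with constant term $y_0$. For $r>0$, the classes of the equivalence relation $\ord(y_i-y_j)\ge r$ on these roots are the \emph{$r$-clusters} at $z$. We put
\[
e_n(z)=\int_{n-1}^\infty\ \sum_{B\text{ an $r$-cluster at }z}f(\#B)\,dr .
\]
\end{definition}
As $f(1)=0$, this number is finite and non-negative. It vanishes for all but finitely many $z$.

\begin{example}
For the singularity $y^2=x^{\mu+1}$ we have $e_n=(2^{1/n}-1)\max(0,\mu+3-2n)$. In particular $e_n=0$ at a node if $n\ge2$.
\end{example}

Let $m$ be the number of roots at $z$. It equals the multiplicity of $z$ unless the vertical line is tangent to $C$ there. If $\mu$ is the Milnor number, Teissier's lemma (see \cite{Wa}) reads
\begin{equation}\label{eq:teissier}
\sum_{i\ne j}\ord(y_i-y_j)=\mu+m-1 .
\end{equation}

\begin{lemma}\label{local}
\begin{itemize}
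\item[(a)] If $m\ge2$, then $\dfrac{\mu}{m-1}+1-(n-1)m\le\dfrac{e_n(z)}{2^{1/n}-1}$.
\item[(b)] If $C$ has a branch of type $A_{2k}$ at $z$, then $2k\le np+\dfrac{e_n(z)}{2^{1/n}-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By concavity of $t^{1/n}$, for $1\le t\le m$ we have
\[f(t)\ge\frac{m^{1/n}-1}{m-1}\,t(t-1)\ge\frac{2^{1/n}-1}{m-1}\,t(t-1).\]
By \eqref{eq:teissier}, the integral of $\sum_B\#B(\#B-1)$ over $r>0$ is $\mu+m-1$. The part with $r\le n-1$ is at most $(n-1)m(m-1)$. This gives (a).

(b) Let now $m\le p$ be the number of roots of the branch. Parametrize it by $x=x_0+T^m$, $y=y(T)$. For this branch \eqref{eq:teissier} becomes
\[\sum_{\epsilon^m=1,\ \epsilon\ne1}\ord_T\bigl(y(T)-y(\epsilon T)\bigr)=2k+m-1 .\]
If $m>2$, then $y-y_0$ has order $2$ in $T$, so the terms with $\epsilon\ne-1$ equal $2$. For odd $m$ we get $2k=m-1<p$. For even $m$ the term with $\epsilon=-1$ equals $2k+3-m$. So each of the $m$ roots lies in an $r$-cluster of size at least two for $r\le(2k+3-m)/m$. Since $f(t)\ge(2^{1/n}-1)t$ for $t\ge2$, we get $e_n(z)\ge(2^{1/n}-1)(2k+3-nm)$.
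\end{proof}

\section{Witt vectors and their properties}
Let $\ell$ be a prime. For a ring $\mathcal A$ of characteristic $\ell$, let $W_n(\mathcal A)$ be the ring of Witt vectors of length $n$ \cite[II.6]{Se}. As a set it is $\mathcal A^n$, with coordinates $X=(X_0,\dots,X_{n-1})$. Sums and products of vectors are always taken in this ring. We give the $i$-th coordinate the \emph{weight} $\ell^i$ and use the following standard facts.
\begin{itemize}
\item[(W1)] The $i$-th component of $X\pm h$ is a polynomial over $\FF_\ell$, homogeneous of weight $\ell^i$ in $(X,h)$. The $i$-th component of $Xh$ is homogeneous of weight $\ell^i$ in $X$ and in $h$ separately.
\item[(W2)] The map $X_0\colon W_n(\mathcal A)\to\mathcal A$ is a ring homomorphism, and the $n$-th power of its kernel is zero. The map $t\mapsto[t]=(t,0,\dots,0)$ is multiplicative. Moreover $W_n(\FF_\ell)=\ZZ/\ell^n$, so $W_n(\mathcal A)$ is a $\ZZ_\ell$-algebra.
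\item[(W3)] The forms $\omega_i=\sum_{j\le i}X_j^{\ell^{i-j}-1}dX_j$ are invariant under translations, and $\omega_i=dX_i$ at the origin.
\end{itemize}
For (W3), note that over $\ZZ$ the form $\ell^i\omega_i$ is the differential of the ghost component $\sum_{j\le i}\ell^jX_j^{\ell^{i-j}}$, which is additive.

Fix a rational number $\lambda\in(0,1]$. For a multi-index $\alpha$ put
\[|\alpha|=\sum_{i\ge0}\ell^i\alpha_i,\qquad\|\alpha\|=\lambda\alpha_0+\sum_{i\ge1}\ell^i\alpha_i ,\]
so that $\lambda|\alpha|\le\|\alpha\|\le|\alpha|$. We write $\Pi=\prod_{i<n}\ell^i$.

\begin{definition}
Let $P$ be a polynomial in $X$ over a field of characteristic $\ell$. Its \emph{degree} $\deg P$ is the largest $\|\beta\|$ such that $X^\beta$ occurs in $P$. Define $\partial_\alpha P$ by
\[P(X+h)=\sum_\alpha\partial_\alpha P(X)\,h^\alpha .\]
The \emph{order} $\ord_uP$ at a Witt vector $u$ is the least $|\alpha|$ with $\partial_\alpha P(u)\ne0$.
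\end{definition}
We have
\begin{equation}\label{eq:der}
\deg\partial_\alpha P\le\deg P,\qquad\ord_u\partial_\alpha P\ge\ord_uP-|\alpha| .
\end{equation}
Indeed, the degree of $(X+h)_i$ in $X$ is $\lambda$ for $i=0$, and at most $\ell^i$ for $i\ge1$. For the second inequality, by (W1) all terms of $P(u+h'+h)$ have weight at least $\ord_uP$ in $(h',h)$.

If the field carries a valuation $v$, we put $v(u)=\min_i v(X_i(u))/\ell^i$ for a Witt vector $u$. By (W1),
\begin{equation}\label{eq:val}
v(u\pm u')\ge\min(v(u),v(u')),\qquad v(uu')\ge v(u)+v(u').
\end{equation}

\section{Orders of vanishing on the Witt group}
In this section $\Bbbk$ is an algebraically closed field of characteristic $\ell$, and $P\in\Bbbk[X]$ is a non-zero polynomial with $\deg P\le D$, where $D$ is a positive integer. We fix $\tau\in(0,1)$ and assume that
\begin{equation}\label{eq:ell}
\ell>\lambda^{-1}\,n!\,(n/\tau)^n .
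\end{equation}

\begin{lemma}\label{product}
The function $X_0$ takes only finitely many values on the set $\{u\in W_n(\Bbbk)\colon\ord_uP>\tau D\}$.
\end{lemma}
\begin{proof}
Put $\theta=\tau/n$ and $Z_j=\{u\colon\ord_uP>j\theta D\}$ for $j=0,\dots,n$. These are closed sets, and $Z_n\subset\dots\subset Z_0=\{P=0\}$. Suppose that $X_0$ is non-constant on a component of $Z_n$. Include this component in a component of $Z_{n-1}$, and so on. All dimensions lie between $1$ and $n-1$, so two consecutive members of the chain coincide.

Thus for some $j<n$ there is a component $Z$ of $Z_j$ which lies in $Z_{j+1}$ and on which $X_0$ is non-constant. Let $b\ge1$ be its codimension, $\KK$ its function field and $\OO$ the local ring of the affine space along $Z$. Let $I$ be the ideal generated by the $\partial_\alpha P$ with $|\alpha|\le j\theta D$. Then $\OO/I\OO$ has finite length.

Let $J,J'\subset\{0,\dots,n-1\}$ be any sets such that $(X_i)_{i\in J}$ is a transcendence basis of $\KK$ over $\Bbbk$ and $(\omega_i)_{i\in J'}$ is a basis of $\Omega_{\KK/\Bbbk}$. Both have $n-b$ elements. In Steps 1 and 2 we show that
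\begin{equation}\label{eq:JJ}
\sum_{i\in J'}i\le\sum_{i\in J}i .
\end{equation}
In Step 3 we derive a contradiction.

\step{Step 1.} Over the field $\Bbbk(X_i\colon i\in J)$, the variety $Z$ becomes an isolated closed point of the scheme defined by $I$ in the $b$ remaining variables. Let $M$ be the denominator of $\lambda$ and substitute $X_i=t_i^{M\deg X_i}$ for $i\notin J$. This is a finite free extension of rank $M^b\prod_{i\notin J}\deg X_i$. By \eqref{eq:der}, the generators of $I$ become polynomials of ordinary degree at most $MD$. By B\'ezout's theorem \cite[\S12.3]{Fu}, applied to $b$ general linear combinations of them, the isolated points of their zero scheme have total degree at most $(MD)^b$. Hence
\[\length\OO/I\OO\le\frac{D^b}{\lambda\prod_{i\notin J}\ell^i}.\]

\step{Step 2.} Let $\xi\in W_n(\KK)$ be the generic point of $Z$. Consider the local homomorphism
\[\psi\colon\OO\to\KK[[h_i\colon i\notin J']],\qquad Q\mapsto Q(\xi+h),\]
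where $h_i=0$ for $i\in J'$. It induces the identity on residue fields. If $dQ=\sum c_i\omega_i$, then by (W3) the linear part of $\psi(Q)$ is $\sum_{i\notin J'}c_i(\xi)h_i$. The differentials of the elements of the maximal ideal of $\OO$ form the kernel of $\bigoplus_i\KK\omega_i\to\Omega_{\KK/\Bbbk}$. By the choice of $J'$, this kernel projects isomorphically onto the coordinates $i\notin J'$. So $\psi$ is surjective on cotangent spaces, and therefore onto every Artinian quotient of its target.

Since $Z\subset Z_{j+1}$, \eqref{eq:der} shows that $\psi(I)$ lies in the ideal generated by the monomials of weight greater than $\theta D$. The number of the remaining monomials is at least the volume of the corresponding simplex, so
\[\length\OO/I\OO\ge\frac{(\theta D)^b}{b!\prod_{i\notin J'}\ell^i}.\]
Together with Step 1 this gives $\prod_{i\in J'}\ell^i\big/\prod_{i\in J}\ell^i\le\lambda^{-1}b!\,\theta^{-b}<\ell$, which proves \eqref{eq:JJ}.

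\step{Step 3.} Let now $J$ be the set of those $i$ for which $dX_i$ is not a linear combination of $dX_0,\dots,dX_{i-1}$ in $\Omega_{\KK/\Bbbk}$. Then $(dX_i)_{i\in J}$ is a basis. As $\Bbbk$ is perfect, $(X_i)_{i\in J}$ is a transcendence basis. The $\omega_i$ are obtained from the $dX_i$ by a unitriangular matrix. Hence $(\omega_i)_{i\in J}$ is a basis too, and each $\omega_i$ with $i\notin J$ is a combination of its members with smaller indices. If such an $\omega_i$ were non-zero on $Z$, we could exchange it for one of these members and violate \eqref{eq:JJ}. Thus $\omega_i=0$ in $\Omega_{\KK/\Bbbk}$ exactly when $i\notin J$.

The Cartier operator \cite[Theorem 7.2]{Ka} is an additive map $\mathcal C$ from closed $1$-forms of $\KK$ to $1$-forms, with
\[\mathcal C(dt)=0,\qquad\mathcal C(t^{\ell-1}dt)=dt,\qquad\mathcal C(t^\ell\omega)=t\,\mathcal C(\omega).\]
So $\mathcal C(\omega_i)=\omega_{i-1}$ for $i\ge1$, and $\omega_i=0$ implies $\omega_{i-1}=0$. It follows that $J=\{b,\dots,n-1\}$. On the other hand, $X_0$ is non-constant on $Z$, so it belongs to a transcendence basis made of coordinates. The indices of this basis have a smaller sum than those of the basis $\omega_b,\dots,\omega_{n-1}$. This contradicts \eqref{eq:JJ}.
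\end{proof}

\begin{proposition}\label{dyson}
Assume that $\lambda>1/p$ and put $\kappa=(\lambda p)^{-1/n}$. Let $u_1,\dots,u_p\in W_n(\Bbbk)$ have pairwise distinct zeroth components. Then
\[\min_i\ord_{u_i}P\le(\kappa+\tau)D .\]
\end{proposition}
\begin{proof}
Otherwise there is a rational $t\in(\kappa,1)$ with $\ord_{u_i}P>(t+\tau)D$ for all $i$. Compactify $W_n(\Bbbk)=\Bbbk^n$ to the weighted projective space determined by $\deg$. It carries an ample $\mathbb Q$-divisor class $H$ such that, for sufficiently divisible $M$, the sections of $MH$ are the polynomials of degree at most $M$. We have $H^n=1/(\lambda\Pi)$.

Fix such an $M$, divisible by $\ell^{n-1}$. Let $\mathfrak a_i$ be the ideal generated by the powers $(X-u_i)_j^{M/\ell^j}$, $0\le j<n$, of the components of $X-u_i$. It defines a complete intersection supported at $u_i$, of multiplicity $M^n/\Pi$. Let $Y$ be the normalized blow-up of the weighted projective space along these $p$ subschemes, and write $\mathfrak a_i\OO_Y=\OO_Y(-ME_i)$. Then $(-E_i)^n=-1/\Pi$ by \cite[\S4.3]{Fu}. So the class $\mathcal L=H-t\sum E_i$ satisfies
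\[\mathcal L^n=(\lambda^{-1}-pt^n)/\Pi<0 .\]
By Kleiman's theorem \cite{Kl}, a nef class has non-negative top self-intersection. To reach a contradiction it is enough to show that $\mathcal L\cdot\Gamma\ge0$ for each irreducible curve $\Gamma\subset Y$.

\step{Case 1.} $\Gamma$ meets at most one of the $E_i$, say none except possibly $E_1$. The generators of $\mathfrak a_1$ have degree at most $M$. They give sections of $M(H-E_1)$ with no common zero over $\Bbbk^n$. Curves at infinity miss $E_1$, so $H-E_1$ is nef. Thus $\mathcal L\cdot\Gamma=(1-t)H\cdot\Gamma+t(H-E_1)\cdot\Gamma\ge0$.

\step{Case 2.} $\Gamma$ meets two of the $E_i$. Its image then passes through two of the $u_i$, so $X_0$ is non-constant on it. By Lemma~\ref{product}, some $Q=\partial_\alpha P$ with $|\alpha|\le\tau D$ does not vanish identically on $\Gamma$. By \eqref{eq:der}, $\deg Q\le D$ and $\ord_{u_i}Q\ge tD$ for all $i$. The function $(X-u_i)_j$ vanishes on $Y$ along $\ell^jE_i$, so $Q$ vanishes along $tDE_i$. A power of $Q$ is therefore a section of a positive multiple of $\mathcal L$ which is not identically zero on $\Gamma$. Hence $\mathcal L\cdot\Gamma\ge0$.
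\end{proof}

\section{Puiseux roots as Witt vectors}
Let $\Sigma\subset\CC$ be the set of zeros of the discriminant of $F$ with respect to $y$. All ramified roots, and all points with $e_n(z)\ne0$, lie over $\Sigma$.

\begin{proposition}\label{lift}
For infinitely many primes $\ell$ there exist an injection $x_0\mapsto\bar x_0$ of $\Sigma$ into $\FF_\ell$, a finite Galois extension $K$ of $\overline{\FF}_\ell(x)$, and vectors $u_1,\dots,u_p\in W_n(K)$ with pairwise distinct zeroth components, with the following properties. Let $v$ be any valuation of $K$ which extends the order of vanishing at a point $\xi\in\overline{\FF}_\ell\cup\{\infty\}$.
\begin{itemize}
\item[(a)] If $\xi$ is finite and not of the form $\bar x_0$, then $v(u_i)\ge0$ for all $i$.
\item[(b)] If $\xi=\bar x_0$, the roots $y_i$ over $x_0$ can be numbered so that
\[v(u_i-u_j)\ge\ord(y_i-y_j)-(n-1),\qquad v(u_i)\ge-(n-1),\]
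and $v(u_i)\ge0$ whenever $y_i$ is unramified. Moreover $v(X_0(u_i))\ge0$ for all $i$.
\item[(c)] If $\xi=\infty$, then $\sum_i\max(0,-v(u_i))\le q$.
\end{itemize}
\end{proposition}
\begin{proof}
\step{Choosing the prime.} Put $\nu=p!$. The roots of $F$ over $x_0\in\Sigma$ are power series in $T$, where $x=x_0+T^\nu$. The roots at infinity are Laurent series in $T$, where $x=T^{-\nu}$. The coefficients of all these series lie in a finitely generated ring $\Lambda\subset\CC$. This is Eisenstein's theorem: after finitely many terms, the recursion for the coefficients of $y_i$ divides only by the leading coefficient of $F_y(x,y_i)$. Adjoin to $\Lambda$ the coefficients of $F$, the set $\Sigma$, the number $1/\nu$, the inverses of the differences of distinct points of $\Sigma$, and the inverse of the leading coefficient of the discriminant.

By Cassels' theorem \cite{Ca}, a finitely generated subring of $\CC$ embeds into $\ZZ_\ell$ for infinitely many $\ell$. Fix such an embedding of $\Lambda$ and denote reduction modulo $\ell$ by a bar. The points $\bar x_0$ are distinct, and they are exactly the zeros of the discriminant of $\bar F$.

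\step{Defining the vectors.} Let $K$ be the splitting field of the separable polynomial $\bar F$ over $\overline{\FF}_\ell(x)$. By (W2) and Hensel's lemma, each root of $\bar F$ is the zeroth component of exactly one root $u_i\in W_n(K)$ of the polynomial $F([x],y)$. The uniqueness persists over any extension of $K$. If $\xi$ is finite, the roots of $\bar F$ lie in the valuation ring $\OO_v$, because $\bar F$ is monic. In case (a) their differences are units, so Hensel's lemma applies in $W_n(\OO_v)$. This proves (a) and the last claim of (b).

\step{Proof of (b).} Let $t^\nu=x-\bar x_0$. Embed $K$ into an algebraic closure of $\overline{\FF}_\ell((t))$ compatibly with $v$, so that $v(t)=1/\nu$. Put
\[\eta=[t]^{-\nu}([x]-x_0)-1 .\]
Its zeroth component vanishes, so $\eta^n=0$. By \eqref{eq:val}, $v(\eta)\ge-1$. Define $\iota(T)=[t](1+\eta)^{1/\nu}$ by the binomial series, whose coefficients lie in $\ZZ_\ell$. Then
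\[\iota(T)^j=[t]^j\sum_{i<n}\binom{j/\nu}{i}\eta^i,\qquad v\bigl(\iota(T)^j\bigr)\ge\frac j\nu-(n-1).\]
Power series in $[t]$ converge in $W_n(\overline{\FF}_\ell[[t]])$. So $\iota$ extends to a homomorphism $\ZZ_\ell[[T]]\to W_n(\overline{\FF}_\ell((t)))$ with $v(\iota(\phi))\ge\ord\phi-(n-1)$, where $\ord T=1/\nu$.

Since $\iota(x_0+T^\nu)=[x]$, we get $F([x],y)=\prod(y-\iota(y_i))$. After renumbering, $u_i=\iota(y_i)$, and the two displayed inequalities of (b) follow. If $y_i$ is unramified, then $u_i$ is a limit of polynomials in $[x]-x_0$ over $\ZZ_\ell$, so $v(u_i)\ge0$.

\step{Proof of (c).} Take $t^\nu=1/x$ and $\iota(T)=[t]$. The same argument gives $v(u_i)\ge\ord_\infty y_i$. By Gauss' lemma for the valuation $\ord_\infty$, we have $\sum_i\max(0,-\ord_\infty y_i)=\deg_xF=q$.
\end{proof}

\begin{remark}
It is essential that $F$ is defined modulo $\ell^n$ and not only modulo $\ell$. In characteristic two there are rational plane curves of large degree whose only singularity is a double point \cite{Ko}.
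\end{remark}

\section{Changes of a determinant upon a collision of roots}
For a Witt vector $u$ let $A(u)$ be the infinite matrix whose $(\alpha,\beta)$ entry is $(\partial_\alpha X^\beta)(u)$, the coefficient of $h^\alpha$ in $(u+h)^\beta$. It is the matrix of translation by $u$. Its columns have finite support, and $A(u+u')=A(u)A(u')$. By (W1), $\partial_\alpha X^\beta$ is homogeneous of weight $|\beta|-|\alpha|$. So over a valued field
\begin{equation}\label{eq:entry}
v(u)\ge r\quad\text{implies}\quad v(A(u)_{\alpha\beta})\ge r(|\beta|-|\alpha|).
\end{equation}

Suppose that we are given vectors $u_1,\dots,u_p$ and a finite set $S$ of pairs $(i,\alpha)$. For $B\subset\{1,\dots,p\}$ we use the following notation.
\begin{itemize}
\item $S_B$ is the set of pairs in $S$ with $i\in B$.
\item $\wt$ of a set of multi-indices, or of pairs, is the sum of the numbers $|\alpha|$ over this set.
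\item $\Theta(j)$ is the least value of $\wt$ on a set of $j$ distinct multi-indices.
\item $G(B)=\Theta(\#S_B)-\wt S_B$.
\item $\Delta_B(u,U)$ is the determinant of $\bigl(A(u_i-u)_{\alpha\beta}\bigr)$, with rows $(i,\alpha)\in S_B$ and columns $\beta\in U$. Here $U$ is a set of $\#S_B$ multi-indices.
\end{itemize}
The Cauchy--Binet formula gives
\begin{equation}\label{eq:cb}
\Delta_B(u,U)=\sum_{U'}\Delta_B(u',U')\det A(u'-u)_{U',U}.
\end{equation}

\begin{lemma}\label{collision}
Let $o_{ij}=o_{ji}\le v(u_i-u_j)$ be real numbers for $i\ne j$. Put $o_{ii}=\infty$ and assume that $o_{ij}\ge\min(o_{ik},o_{kj})$. Let $G_B(\rho)$ be the sum of $G(B')$ over those classes $B'$ of the relation $o_{ij}\ge\rho$ on $B$ which have at least two elements. If $o_{ij}\ge r$ and $v(u_i-u)\ge r$ for all $i,j\in B$, then
\[v(\Delta_B(u,U))\ge r(\wt U-\wt S_B)+\int_r^\infty G_B(\rho)\,d\rho .\]
\end{lemma}
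\begin{proof}
We use induction on $\#B$. For $\#B=1$ the claim follows from \eqref{eq:entry}. Otherwise let $r'\ge r$ be the least $o_{ij}$ on $B$, and let $u'$ be one of the $u_i$ with $i\in B$. The relation $o_{ij}>r'$ splits $B$ into smaller sets. Each of them satisfies the hypothesis with $r'$ and $u'$. The Laplace expansion along the corresponding blocks of rows gives, for any $U'$,
\[v(\Delta_B(u',U'))\ge r'(\wt U'-\wt S_B)+\int_{r'}^\infty G_B(\rho)\,d\rho .\]
Now $\wt U'-\wt S_B\ge G(B)$, and $G_B(\rho)=G(B)$ for $\rho\le r'$. So the inequality remains true with $r$ in place of $r'$. Finally $v(u'-u)\ge r$, hence $v(\det A(u'-u)_{U',U})\ge r(\wt U-\wt U')$ by \eqref{eq:entry}. We conclude by \eqref{eq:cb}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $C=\{F=0\}$ be a reduced curve, where $F$ is monic of degree $p\ge2$ in $y$ and has degree $q$ in $x$. Let $R=p-\chi(\hat C)$. Then for every integer $n\ge1$ and every $\lambda\in[1/p,1]$
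\begin{equation}\label{eq:main}
\sum_{z\in C}e_n(z)\le\frac{n+1}{n}\,(\lambda p)^{1/n}\Bigl(\frac q\lambda+2(n-1)R\Bigr).
\end{equation}
\end{theorem}
\begin{proof}
By continuity we may assume that $\lambda$ is rational and $\lambda>1/p$. We choose first a small $\tau>0$, then a prime $\ell$ satisfying \eqref{eq:ell} together with the data of Proposition~\ref{lift}, and finally a large integer $D$. The constants in $O(\tau)$ below depend on $C$, $n$ and $\lambda$, but not on $\ell$ or $D$.

\step{Step 1.} Put $\kappa=(\lambda p)^{-1/n}$ and $a=(\kappa+2\tau)D$. Consider the matrix $\bigl(A(u_i)_{\alpha\beta}\bigr)$ with rows $(i,\alpha)$, $|\alpha|<a$, and columns $\beta$, $\|\beta\|\le D$. A relation between its columns would be a non-zero polynomial of degree at most $D$ and of order at least $a$ at each $u_i$. By Proposition~\ref{dyson} there is none. So we can choose a set $S$ of rows which gives a non-zero maximal minor $\Delta\in K$.

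Let $s=\#\{\alpha\colon|\alpha|<a\}$. As $D\to\infty$ we have $s\sim a^n/(n!\,\Pi)$, and the number of columns is asymptotic to
\[\frac{D^n}{\lambda\,n!\,\Pi}\sim ps\Bigl(\frac{\kappa}{\kappa+2\tau}\Bigr)^n .\]
Each index $i$ occurs in $S$ at most $s$ times. So for large $D$ each index occurs $(1-O(\tau))s$ times. The $j$-th smallest of the numbers $|\alpha|$ is asymptotic to $(n!\,\Pi j)^{1/n}$. Hence $\Theta(j)\sim\frac n{n+1}as\,(j/s)^{1+1/n}$ as $j,D\to\infty$. Since $\wt S_B\le\#B\cdot\Theta(s)$, for large $D$ and every $B$ we get
\begin{equation}\label{eq:gain}
G(B)\ge\frac n{n+1}\,as\,\bigl(f(\#B)-O(\tau)\bigr).
\end{equation}

\step{Step 2.} We estimate $v(\Delta)$ in the three cases of Proposition~\ref{lift}. In case (a) we have $v(\Delta)\ge0$. In case (c), \eqref{eq:entry} and $|\beta|\le D/\lambda$ give
\[v(\Delta)\ge-sDq/\lambda .\]

In case (b) put $o_{ij}=\ord(y_i-y_j)-(n-1)$, and let $B$ be a class of the relation $o_{ij}>0$. Let $u$ be one of the $u_i$ with $i\in B$, chosen with $y_i$ unramified if this is possible. By Lemma~\ref{collision} with $r=0$, all minors $\Delta_B(u,U')$ have valuation at least $\int_0^\infty G_B$.

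We pass to $\Delta_B(0,U)$ by \eqref{eq:cb}. If $B$ contains an unramified root, then $A(u)$ is integral and nothing is lost. Otherwise all roots in $B$ are ramified. As a polynomial in $h$, the component $(u+h)_0$ has integral coefficients, and those of $(u+h)_j$ have valuation at least $-(n-1)\ell^j$. So the entries of $A(u)$ in the columns with $\|\beta\|\le D$ have valuation at least $-(n-1)D$. We thus lose at most $(n-1)sD\cdot\#B$.

Let $R(x_0)$ be the number of ramified roots over $x_0$. For $\rho>0$, the classes of $o_{ij}\ge\rho$ are the $(\rho+n-1)$-clusters at the points over $x_0$. Expanding $\Delta$ along the blocks $S_B$ and using \eqref{eq:gain}, we obtain
\[v(\Delta)\ge\frac n{n+1}\,as\Bigl(\sum_{z\text{ over }x_0}e_n(z)-O(\tau)\Bigr)-(n-1)sD\,R(x_0).\]

\step{Step 3.} These estimates hold for all valuations of $K$ over a given point. The norm of $\Delta$ is a non-zero rational function of $x$, so its orders add up to zero. Since $\sum R(x_0)\le2R$, we get
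\[\frac n{n+1}\,as\Bigl(\sum_ze_n(z)-O(\tau)\Bigr)\le sD\Bigl(\frac q\lambda+2(n-1)R\Bigr).\]
We divide by $as$, use $D/a\le(\lambda p)^{1/n}$ and let $\tau$ tend to $0$.
\end{proof}

\begin{example}
For the curve $y^p=x^q$ with $q\ge np$ we have $e_n(0)=(p^{1/n}-1)(q-(n-1)p)$ and $R<p$. Take $\lambda=1$ and let first $q$ and then $p$ tend to infinity. The ratio of the two sides of \eqref{eq:main} tends to $n/(n+1)$. So the exponent $1/n$ is sharp for every $n$.
\end{example}

\begin{example}\label{excube}
Let $k\ge2n$, and let $C$ be the union of the $p=2^n$ graphs $y=\sum_{i\in I}(x-i)^k$, where $I\subset\{1,\dots,n\}$. Here $q\le pk$ and $R=0$. Over each of the points $x=1,\dots,n$ the roots form $p/2$ pairs with order of contact $k$. So the left hand side of \eqref{eq:main} is at least $\frac12pk\ln2$, while for $\lambda=1$ the right hand side is at most $4pk$. The orders of contact of these pairs add up to at least $\frac12q\log_2p$. Thus a logarithm cannot be avoided in the generality of Theorem~\ref{main}.
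\end{example}

\section{Application to signatures and to polynomial curves}
The link $L$ of a singular point has a Seifert matrix of size $\mu$. So $|\sigma_\zeta(L)|\le\mu$ for all $\zeta$. Also $w(L)\le-\sigma(L)\le\mu$, and $w(L)=0$ for a node \cite[Section 5]{Bo}.

\begin{corollary}\label{corsig}
Let $C$ be an irreducible curve of degree $d\ge2$ and geometric genus $g$. Let $z_1,\dots,z_s$ be any of its singular points, with links $L_k$, multiplicities $m_k$, Milnor numbers $\mu_k$, and with $r$ branches in total.
\begin{itemize}
\item[(a)] For $n=\lceil\log_2(d^2/(d+g))\rceil$ and every $\zeta$ we have
\[\sum_k\frac{|\sigma_\zeta(L_k)|}{m_k-1}\le\sum_k\frac{\mu_k}{m_k-1}\le12(n+1)^2(d+g)+(n-1)r .\]
If $s=1$, the term $(n-1)r$ can be omitted.
\item[(b)] We have $\displaystyle\sum_k\frac{\mu_k-(m_k-1)^2}{m_k-1}\le19\,d\sqrt{d+g}$.
\item[(c)] If all $m_k$ are equal to $2$, then $\sum_kw(L_k)\le38\,d\sqrt{d+g}$.
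\end{itemize}
\end{corollary}
\begin{proof}
Put $N=d+g$. By the genus formula $d\le N\le d^2/2$. In generic linear coordinates $p=d$, $q\le d$, $R\le2N$, and there are exactly $m_k$ roots at $z_k$. Theorem~\ref{main} with $\lambda=d/N$ and Lemma~\ref{local}(a) give, for every $n\ge1$,
\begin{equation}\label{eq:alln}
\sum_k\Bigl(\frac{\mu_k}{m_k-1}+1-(n-1)m_k\Bigr)\le\frac{(n+1)(4n-3)}{n(2^{1/n}-1)}\,N\Bigl(\frac{d^2}N\Bigr)^{1/n}.
\end{equation}
For $n$ as in (a), the last factor is at most $2$. Since $n(2^{1/n}-1)\ge\ln2$, the right hand side is at most $12n(n+1)N$. The ramification index of a branch at $z_k$ equals its multiplicity, so $\sum m_k\le r+R\le r+2N$. If $s=1$, we use $m_1\le N$ instead. This proves (a).

Part (b) is \eqref{eq:alln} for $n=2$. Part (c) follows from (b), because $w(L_k)\le2(\mu_k-1)$ at a double point.
\end{proof}

The next statement improves \cite[Corollary 5.19]{Bo}. The degrees need not be coprime.

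\begin{corollary}\label{corpol}
Let $C$ be the image of $t\mapsto(x(t),y(t))$, where $x(t)$ and $y(t)$ are polynomials of degrees $p$ and $q$, with $2\le p\le q$. If $C$ has a branch of type $A_{2k}$, then
\[k\le\tfrac32(n+1)(q+2np),\qquad\text{where }n=\lceil\log_2p\rceil .\]
\end{corollary}
\begin{proof}
The curve $\hat C$ is rational with one place at infinity, so $\hat C\cong\CC$. The bound increases with $p$ and $q$, so we may replace the parametrization by the normalization map. Then $F$ can be taken monic of degree $p$ in $y$ and of degree $q$ in $x$, and $R=p-1$. Theorem~\ref{main} with $\lambda=1$ and Lemma~\ref{local}(b) give
\[2k\le np+\frac{2(n+1)}{\ln2}\bigl(q+2(n-1)p\bigr)\le3(n+1)(q+2np).\qedhere\]
\end{proof}

\begin{remark}
This bound is smaller than $pq/4$ as soon as $p\ge2000$. The number $k$ is also the order of a weak focus of the Li\'enard system associated with the two polynomials (see \cite{CL,BZ}). So this order is $O(d\log^2d)$ for polynomial Li\'enard systems of degree at most $d$.
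\end{remark}

\begin{example}\label{exsharp}
Let $m<d$ be coprime. The rational curve $y^m=x^d$ has a point of multiplicity $m$ with $\mu=(m-1)(d-1)$. The curve $(y-x^j)^2=y^{2j+1}$ is the image of the irreducible curve $x^j=t^2-t^{2j+1}$ under $y=t^2$. It has a double point with $\mu=2j^2+j-1$, while $d+g\le2j^2+j+1$.

It follows that, for $d\ge3$ and $g\le d^2$, irreducible curves of degree at most $d$ and genus at most $g$ can have a double point with $\mu$ of order $d+g$. For a double point $|\sigma|=\mu$. So \eqref{eq:intro} is optimal up to its logarithmic factor. Likewise, the parametrizations $(t^2,t^{2k+1})$ show that polynomial curves with degrees at most $p$ and $q$ reach $k=\lfloor(q-1)/2\rfloor$.
\end{example}

It remains open whether $k=O(p+q)$ in Corollary~\ref{corpol}. By Example~\ref{excube}, a proof would have to use something that Theorem~\ref{main} does not, such as the irreducibility of the curve or the restriction to a single point.

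\end{document}
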